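\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Rot}{\mathsf{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the Persistence of Localization in\\ Multidimensional Disordered Anharmonic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the anharmonic Klein--Gordon crystal and the nonlinear Schr\"odinger equation on $\Z^d$, with a random potential for which the linear problem is localized at all energies. It is shown that in any dimension a prescribed, rapidly decaying, initial state evolves almost periodically and stays localized for all times, with a probability which tends to one as the anharmonicity tends to zero. The proof rests on a form of spectral averaging which applies to arbitrary linear combinations of energy levels, and requires no condition on the eigenfunctions' profiles.\\[2ex]
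(2020 Mathematics Subject Classification: 37K55, 37K60, 47B80, 82B44)
\end{abstract}

\section{Introduction}

This paper concerns the fate of a wave packet in a weakly nonlinear disordered medium. We show that if the linear medium is completely localized then, with high probability, the packet never spreads. The main step is a statement about the linear problem: every linear combination of energy levels responds to some value of the potential, however many levels it involves and however much their eigenfunctions overlap. It is related to the multiparameter spectral averaging of Aizenman and Warzel \cite{AW}.

To be specific, let $H=-\Delta+V$ act in $\ell^2(\Z^d)$, where $0\le-\Delta\le 4d$ is the nearest-neighbor Laplacian. Our interest is in $d\ge2$, though nothing in the argument excludes $d=1$. The equations of motion are
\begin{equation}\label{KG}
\ddot q=-Hq-\beta q^3
\end{equation}
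for the real displacements $q(t,x)$ of a crystal, and
\begin{equation}\label{NLS}
i\dot u=Hu+\beta|u|^2u
\end{equation}
for a complex field, with $\beta\in\R$. We write $H_S$ for the restriction of $H$ to $\ell^2(S)$, and $P_J(H_S)$ for its spectral projections. The norm $|x|$ is the maximum norm, $\Lambda_r(x)=\{y\in\Z^d:|y-x|\le r\}$, and a \emph{box} is a product of finite integer intervals. Two assumptions are in force throughout.
\begin{description}
\item[Assumption D:] The $V_x$ are independent, with a common density $\rho$ which is Lipschitz continuous and strictly positive on an interval $[v_-,v_+]\subset(0,\infty)$, and vanishes elsewhere.
\item[Assumption L:] There are $C_0,\gamma>0$ such that the normalized eigenfunctions of $H_B$ satisfy, for all boxes $B$ and $x,y\in B$,
\begin{equation}\label{loc}
\E\Big[\sum_i|\psi_i(x)\psi_i(y)|\Big]\le C_0\,e^{-\gamma|x-y|}.
\end{equation}
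\end{description}
Assumption D covers Anderson's uniform distribution. For \eqref{NLS} the condition $v_->0$ is immaterial, since a constant in $V$ only changes the phase of $u$. Assumption L holds in every dimension at strong disorder, i.e., when $\|\rho\|_\infty$ is below a threshold depending on $d$ \cite{AM,A94,AWbook}.

Whether localization survives the nonlinearity in such systems was asked by Fr\"ohlich, Spencer and Wayne \cite{FSW}; see \cite{FKS12} for a review. The published results are mainly of three kinds.
\begin{enumerate}
\item {\bf Models without hopping.} If the linear part consists of uncoupled oscillators with independent frequencies, there are invariant tori of infinite dimension, with amplitudes which decay faster than exponentially \cite{FSW,Po}.
\item {\bf Special solutions.} Equation \eqref{NLS} has localized periodic solutions \cite{AF}. It has quasi-periodic ones at strong disorder \cite{BW} and, for $d=1$, at any disorder \cite{LW}. These have finitely many frequencies, and their initial values are an output of the construction.
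\item {\bf Long but finite times.} For $d=1$, localization of general initial data is controlled on time scales which diverge as the small parameters vanish \cite{WZ,CSZ}; see also the perturbation theory of \cite{FKS09}. For \eqref{KG} in thermal equilibrium such results are in \cite{DHP}.
\end{enumerate}
Simulations at moderate $\beta$ show unlimited subdiffusive spreading \cite{PS,FlKS}. On the other hand, Johansson, Kopidakis and Aubry conjectured that a sufficiently weak packet has a positive probability of being almost periodic and never spreading \cite{JKA,Au}. Theorem~\ref{main} proves this in every dimension, for both equations, with a probability close to one.

The obstacle lies in the small denominators $\sum_ik_iE_i$, or $\sum_ik_i\sqrt{E_i}$, formed with the eigenvalues of $H$. The idea of \cite{AW} is to trade values of the potential for eigenvalues as integration variables. By the Feynman--Hellmann formula the Jacobian matrix consists of the profiles $\psi_i(y)^2$, and the multiplicity of the map is controlled algebraically, the characteristic polynomial being affine in each $V_y$. For the present purpose one might thus hope for a bound
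\begin{equation}\label{guess}
\max_y\Big|\frac{\partial}{\partial V_y}\sum_ik_iE_i\Big|=\max_y\Big|\sum_ik_i\,\psi_i(y)^2\Big|\ \stackrel{??}{\ge}\ c\,\max_i|k_i| .
\end{equation}
Such independence of the profiles is a hypothesis in \cite{AW}. The related estimates of \cite{Kl,LW,DHP} concern a fixed number of levels, whereas here the number is unbounded.

Section~\ref{sec:ex} recalls why \eqref{guess} can fail, and describes a remedy. The valid substitute, Theorem~\ref{flat}, and its dynamical consequence are presented in Section~\ref{sec:main}. The appendices contain the estimates on typical configurations.

\section{A two-level example}\label{sec:ex}

As in \cite{AW}, much can be learned from a $2\times2$ matrix. Let its diagonal entries be $v$ and $0$, and its off-diagonal entries $t>0$. The eigenvalues satisfy
\begin{equation}
F(v):=k_1E_++k_2E_-=\frac{k_1+k_2}2\,v+\frac{k_1-k_2}2\sqrt{v^2+4t^2}.
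\end{equation}
At $v=0$ the two profiles coincide, so that \eqref{guess} fails for $k=(1,-1)$. Nevertheless $F$ is not constant. It continues analytically around the pair of branch points $\pm2it$, and on a circle enclosing both
\begin{equation}\label{res}
\frac1{2\pi i}\oint F(v)\,dv=\pm(k_1-k_2)\,t^2 .
\end{equation}
Thus a combination which is nearly constant must give nearly equal coefficients to two levels which undergo an avoided crossing.

This suggests the following plan. In a large system a moving level crosses a dense set of others, which obstruct analytic continuation. Within distance $R$ and an energy range $\alpha$ there are about $\alpha R^d$ crossings. Each is exponentially narrow in $R$, and costs about $1/R$ in harmonic measure. Continuation is therefore possible for $\alpha\ll R^{1-d}$. This range is short, but it is much longer than the level spacing $R^{-d}$. Applying \eqref{res} at many different sites, one can then pass in small steps through the bulk of the spectrum, and find that $k$ is constant there. For constant $k$ the bound \eqref{guess} does hold, since $\sum_i\psi_i(y)^2=1$. The levels near the spectral edges are too sparse to be reached in this way, but they are few enough to be separated directly.

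\section{Localization for all times}\label{sec:main}

\subsection{Statement of the main result}

We denote the state of the system by $U=(q,\dot q)$ for \eqref{KG}, and by $U=(u,\bar u)$ for \eqref{NLS}.

\begin{theorem}\label{main}
Let {\bf D} and {\bf L} hold, and fix $a,\mu>0$ and $0<\zeta\le1$. There is $A_0<\infty$ with the following property. Let $A\ge A_0$ and $|\beta|\le A^{-2}$, and let $U_0$ be a non-random initial state with $|U_0(x)|\le e^{-a|x|^\zeta}$. Then, with probability at least $1-(\log A)^{-\mu}$, the solution of \eqref{KG}, respectively \eqref{NLS}, exists for all times, is an almost periodic function of $t$ with values in $\ell^2$, and satisfies
\begin{equation}\label{decay}
\sup_{t\in\R}|U(t,x)|\ \le\ A\,\exp\Big(-\tfrac1{12}\min\{a,\gamma\}\,|x|^\zeta\Big),\qquad x\in\Z^d .
\end{equation}
\end{theorem}

The theorem applies, in particular, to the excitation of a single site. By \eqref{decay}, all spatial moments of the packet remain bounded. The hopping is not treated as a perturbation: beyond {\bf L}, no condition is placed on the strength of the disorder. No claim is made about the exceptional configurations or about larger $\beta$, so there is no conflict with the spreading which is seen numerically.

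\subsection{Linear combinations of energy levels}

Let $\Sigma=[v_-,v_++4d]$, which contains the spectra of all $H_S$. Let $f$ be holomorphic near $\Sigma$, and real with $f'>0$ on $\Sigma$. The cases needed are $f(E)=\sqrt E$ and $f(E)=E$. A \emph{mode} of a box $B$ is an eigenvalue of $H_B$ together with a real normalized eigenfunction $\psi$. Its \emph{center} $x_\psi$ is a point at which $|\psi|$ is maximal.

\begin{theorem}\label{flat}
Fix $\mu>0$ and $0<\theta<1$. For all large $L$ there is an event $\G_L$, of probability at least $1-L^{-\mu}$, on which the modes $(E_i,\psi_i)$ of $\Lambda=\Lambda_{2L}(0)$, with centers $x_i$, have the following property. If $k$ is any real vector with $\max_i|k_i|=|k_j|=1$ and $|x_j|\le\frac32L$, then
\begin{equation}\label{eq:flat}
\frac1{m!}\Big|\frac{\partial^m}{\partial V_y^m}\sum_ik_if(E_i)\Big|\ \ge\ \exp(-L^\theta)
\end{equation}
for some site $y$ with $|y-x_j|\le L^\theta$ and some $1\le m\le L^\theta$.
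\end{theorem}

It matters that $\G_L$ does not depend on $k$. In this subsection and in the appendices all boxes lie in $\Lambda$. The letters $C,c$ denote positive constants, which may change from line to line and depend on the fixed parameters, but not on $L$. We set $\lambda=\log L$ and
\begin{gather*}
R=L^{\theta/2},\qquad \alpha_1=R^{\frac14-d},\qquad\alpha_2=R^{\frac12-d},\qquad\alpha_3=R^{\frac34-d},\\
\lambda_*=\lambda^{2d+5},\qquad n_*=\lceil\lambda^{2d+2}\rceil,\qquad \epsilon=\lambda^{-1/(2d^2)},\qquad\Sigma_0=[v_-+\epsilon,\,v_++4d-\epsilon].
\end{gather*}

\begin{definition}
A site $y$ is a \emph{probe} for an interval $J$ if there is a box $Q\supset\Lambda_{\lambda_*}(y)$ whose eigenvalues are at least $\alpha_3$ apart, and which has a mode with $E\in J$ and $\psi(y)^2\ge R^{-1/8}$.
\end{definition}

The next two lemmas are proved in Appendices~\ref{app:typ} and \ref{app:stab}.

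\begin{lemma}[Typical configurations]\label{typ}
For large $L$, the following hold on an event $\G_L$ of probability at least $1-L^{-\mu}$.
\begin{description}
\item[\rm(G1)] Every mode of every box $B$ satisfies, for all $x\in B$,
\[L^{-C(1+|x-x_\psi|)}\le|\psi(x)|\le L^Ce^{-\gamma|x-x_\psi|}.\]
\item[\rm(G2)] The eigenvalues of every box $B$ are at least $L^{-C}$ apart, and $\Tr P_J(H_B)\le\lambda^2(1+|B||J|)$ for all intervals $J$.
\item[\rm(G3)] Let $Q=\Lambda_{\lambda^2}(y)\subset\Lambda$ and $g_Q(E)=(E-H_Q)^{-1}(y,y)$. If each of $E',E''$ is an eigenvalue of some box disjoint from $Q$, then
\[\dist(E',\sigma(H_Q))\ge L^{-C},\qquad|g_Q(E')-g_Q(E'')|\ge L^{-C}|E'-E''|.\]
\item[\rm(G4)] Every cube of radius $R/10$ in $\Lambda$ contains a probe for every interval $J\subset\Sigma_0$ of length $\alpha_1$.
\item[\rm(G5)] Call $x$ exceptional if $\Lambda_{\lambda^2}(x)$ has an eigenvalue within $2\epsilon$ of an endpoint of $\Sigma$. The exceptional sites in any cube of radius $n_*^6$ in $\Lambda$ can be covered by at most $\lambda$ cubes of radius $2\lambda^2$.
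\end{description}
\end{lemma}

\begin{lemma}[Stability of modes]\label{stab}
Let $V\in\G_L$, and let $\eta=L^{-C_1}$ with $C_1$ large enough.
\begin{enumerate}
\item[(a)] Each mode of a box continues holomorphically to the complex potentials $W$ with $\|W-V\|_\infty\le10\eta$. There $\sum_x\psi(x)^2=1$ and $\partial E/\partial W_y=\psi(y)^2$, the eigenvalue moves by at most $10\eta$, and the upper bound in {\rm(G1)} persists.
\item[(b)] Suppose that the boxes $B$ and $B'$ coincide within distance $r\ge\lambda^2/2$ of the center of a mode $(E,\psi)$ of $B$. Then $B'$ has a mode $(E',\psi')$, its \emph{partner}, such that for all these $W$
\[|E-E'|+\|\psi-\psi'\|\le L^Ce^{-\gamma r}.\]
The two centers are at most $C\lambda$ apart, and distinct modes have distinct partners.
\item[(c)] At most $Cr^d$ modes of a box are centered in a cube of radius $r\ge\lambda^2$.
\end{enumerate}
\end{lemma}

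We turn to the dependence on a single value of the potential. Fix $V\in\G_L$, a box $B$, and a site $y$ with $\Lambda_{\lambda_*}(y)\subset B$. Let $H(v)$ be $H_B$ with $V_y$ replaced by $V_y+v$. For the modes of $B$ we put
\[
p_i=\psi_i(y)^2,\quad r_i=|x_i-y|,\quad g(z)=\sum_i\frac{p_i}{z-E_i},\quad G_l=\sum_{i\ne l}\frac{p_i}{E_l-E_i}.
\]
The characteristic polynomial is affine in $v$:
\begin{equation}\label{char}
\det(z-H(v))=(1-vg(z))\prod_i(z-E_i).
\end{equation}
A mode is called \emph{near} if $r_i\le3\lambda^2$, and \emph{remote} otherwise. For a remote mode $l$, the number $t_l:=e^{-\gamma r_l/4}$ is smaller than any fixed power of $1/L$, and $p_l\le L^Ct_l^8$.

\begin{lemma}[Remote modes]\label{remote}
For distinct remote modes $l,l'$ one has $|G_l|\le L^C$ and $|G_l-G_{l'}|\ge L^{-C}$. On the set where $|v|\le1$ and $|1-vG_l|>t_l$, the matrix $H(v)$ has exactly one eigenvalue $E_l(v)$ within distance $t_l^2$ of $E_l$, and this eigenvalue is holomorphic in $v$. Where also $|1-vG_l|\ge\eta$,
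\begin{equation}\label{pole}
f(E_l(v))-f(E_l)=f'(E_l)\,\frac{p_l\,v}{1-vG_l}\,\big(1+O(t_l)\big).
\end{equation}
\end{lemma}

\begin{proof}
The upper bound on $G_l$ follows from (G2). The mode $l$ has a partner in $B\cap\Lambda_{\lambda^2}(x_l)$, which is disjoint from $Q=\Lambda_{\lambda^2}(y)$. By (G2) and (G3) there is a circle about $E_l$, of radius $L^{-C}$, which stays at distance at least $L^{-C}$ from the spectra of $H_B$ and $H_Q$, and encloses no point of these other than $E_l$. On this circle, the resolvent identity and (G1) give $g-g_Q=O(e^{-c\lambda^2})$. Averaging over it, we get $G_l=g_Q(E_l)+O(e^{-c\lambda^2})$. Replacing $E_l$ by its partner's eigenvalue produces an error of the same form. The separation of the $G_l$ now follows from (G3) and (G2).

Write $g(z)=p_l/(z-E_l)+g_l(z)$. By \eqref{char}, the eigenvalues in the disc $|z-E_l|\le t_l^2$ are the zeros of
\[(z-E_l)(1-vg_l(z))-vp_l .\]
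In this disc $|g_l(z)-G_l|\le L^Ct_l^2$. On its boundary the displayed function thus differs by at most $L^Ct_l^4$ from $(z-E_l)(1-vG_l)$, whose modulus exceeds $t_l^3$. By Rouch\'e's theorem there is exactly one zero. It satisfies $z-E_l=vp_l/(1-vg_l(z))$, which yields \eqref{pole}.
\end{proof}

We fix $C_1$ so large that $\eta\le\alpha_2/4$, and that the points $1/G_l$, for remote $l$ with $G_l\neq0$, are at distance at least $3\eta$ from $0$ and from each other. Given real coefficients $|k_i|\le1$, let
\[F_y(v)=\sum_ik_i\big[f(E_i(v))-f(E_i)\big],\qquad|v|\le\eta .\]
We say that $k$ is \emph{flat at $y$} if $|F_y(v)|\le e^{-R\lambda^3}$ on this disc. The following is the counterpart of \eqref{res}.

\begin{lemma}[Avoided crossings]\label{cross}
Let $B$ have diameter at most $2R\lambda^4$, and let $y$ be a probe for an interval $J$ of length $\alpha_1$. Let $i_0$ be the partner in $B$ of the mode which appears in the definition of the probe. If $k$ is flat at $y$, then
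\[|k_j-k_{i_0}|\le e^{-R}\]
for each remote mode $j$ with $r_j\le2R$ and $\dist(E_j,J)\le2\alpha_1$.
\end{lemma}

\begin{proof}
We first continue $F_y$ analytically. By (G1) and Lemma~\ref{stab}, the mode $i_0$ is near, $p_{i_0}\ge\frac12R^{-1/8}$, and the eigenvalues of the modes with $r_i\le\lambda_*/2$ are at least $0.9\,\alpha_3$ apart. About each near eigenvalue $E_i$ draw a circle, with radius between $\alpha_3/5$ and $\alpha_3/4$, which stays at distance $L^{-C}$ from all eigenvalues. On these circles $|g|\le6/\alpha_3$. Hence, by \eqref{char}, no eigenvalue of $H(v)$ meets them as long as $|v|\le\alpha_2$. The sum $S_i(v)$ of $f$ over the eigenvalues inside the $i$-th circle is therefore holomorphic in that whole disc.

For remote $l$, let $\hat k_l=k_i$ if $E_l$ lies inside the $i$-th circle, and $\hat k_l=0$ if it lies inside none. Then
\begin{equation}\label{cont}
F_y(v)=\sum_{i\ \rm near}k_iS_i(v)+\sum_{l\ \rm remote}(k_l-\hat k_l)f(E_l(v))+{\rm const}.
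\end{equation}
Let $\mathcal C$ be the set of remote $l$ with $|G_l|\ge1/(2\alpha_2)$, and for these put $v_l=1/G_l$. By Lemma~\ref{remote}, $E_l(v)$ is holomorphic throughout $|v|\le\alpha_2$ if $l\notin\mathcal C$. If $l\in\mathcal C$, it is holomorphic there outside the single hole $|v-v_l|<t_l$. Thus \eqref{cont} continues $F_y$ to the disc with these holes removed, and there $|F_y|\le L^C$.

Next we count the holes. If $l\in\mathcal C$, then $E_l$ is within $3\alpha_2$ of one of the at most $C\lambda^{2d}$ near eigenvalues. In particular $r_l>\lambda_*/2$. Passing to partners in $B\cap\Lambda_{2r}(y)$ and using (G2), we find at most $C\lambda^{2d+2}(1+\alpha_2r^d)$ such modes with $r_l\le r$. Summation over dyadic values of $r$ gives
\begin{equation}\label{cap}
\sum_{l\in\mathcal C}\frac1{r_l}\le C\lambda^{2d+2}\Big(\frac1{\lambda_*}+\lambda\,\alpha_2\,(R\lambda^4)^{d-1}\Big)\le C\lambda^{-3}.
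\end{equation}
On the annulus $\eta\le|v|\le\alpha_2$, with the holes removed, consider the harmonic function
\[
h(v)=\frac{\log(\alpha_2/|v|)}{\log(\alpha_2/\eta)}-\sum_{l\in\mathcal C}\frac{\log(3\alpha_2/|v-v_l|)}{\log(3\alpha_2/t_l)} .
\]
The terms of the sum are nonnegative. Hence $h\le1$ on $|v|=\eta$, and $h\le0$ on the rest of the boundary. Flatness and the maximum principle imply
\begin{equation}\label{twoconst}
|F_y(v)|\le L^C\exp\big(-R\lambda^3\,h(v)\big).
\end{equation}

Now let $j$ be as in the statement. Since $|E_j-E_{i_0}|\le4\alpha_1$, we have $\hat k_j=k_{i_0}$ and
\[|G_j|\ge\frac{R^{-1/8}}{8\alpha_1}-\frac C{\alpha_3}\ge\frac4{\alpha_2}.\]
So $j\in\mathcal C$, and the circle $|v-v_j|=\eta$ lies in $2\eta\le|v|\le\alpha_2/2$. It encloses no hole other than that of $j$, and stays at distance at least $\eta$ from all $v_l$. By \eqref{cap}, on this circle $h\ge c\lambda^{-1}-C\lambda^{-2}$. Hence $|F_y|\le e^{-cR\lambda^2}$ there, by \eqref{twoconst}.

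Integrate \eqref{cont} over this circle. Only the term $l=j$ contributes, and \eqref{pole} gives
\[
\frac1{2\pi i}\oint F_y\,dv=-(k_j-k_{i_0})\,f'(E_j)\,p_j\,\big(v_j^2+O(t_j)\big).
\]
As $|v_j|\ge3\eta$, and $p_j\ge e^{-CR\lambda}$ by (G1), the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Put $x_*=x_j$, and suppose that \eqref{eq:flat} fails for all the indicated $y$ and $m$. The function $F_y$, formed with the modes of $\Lambda$, is bounded by $L^C$ on $|v|\le10\eta$. Its Taylor series then shows that $|F_y|\le\exp(-L^\theta)$ on $|v|\le\eta$, for each $y\in\Lambda_R(x_*)$.

We pass to the box $B=\Lambda_{R\lambda^4}(x_*)$. The coefficients of the modes centered within $R\lambda^4/2$ of $x_*$ are transferred to their partners in $B$, and the other modes of $B$ receive the coefficient zero. By Lemma~\ref{stab}(a,b) this changes $F_y$ by $O(e^{-cR\lambda^4})$. The new vector, still called $k$, is thus flat at every $y\in\Lambda_R(x_*)$. It has $|k_j|=1$ for a mode $j$ centered within $C\lambda$ of $x_*$. From here on all modes are those of $B$.

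\emph{The coefficients are constant in the bulk.} Let $J\subset\Sigma_0$ have length $\alpha_1$. Consider two modes centered in $\Lambda_R(x_*)$, with energies within $2\alpha_1$ of $J$. Applying (G4) to three well separated cubes in $\Lambda_{2R/3}(x_*)$, we find a probe for $J$ from which both modes are remote. By Lemma~\ref{cross} their coefficients differ by at most $2e^{-R}$. Moreover, the probe supplies a mode which is centered in $\Lambda_R(x_*)$ and has its energy within $\alpha_1$ of $J$. We may therefore step through $\Sigma_0$ by $C/\alpha_1$ consecutive intervals. This gives a number $\kappa\in[-1,1]$ such that
\begin{equation}\label{const}
|k_i-\kappa|\le e^{-R/2}\qquad\mbox{if $x_i\in\Lambda_R(x_*)$ and $E_i\in\Sigma_0$.}
\end{equation}

\emph{The constant is negligible.} Let $\mathcal E$ be the set of modes centered in $\Lambda_{n_*^6}(x_*)$ with energy outside $\Sigma_0$. Their centers are exceptional, by Lemma~\ref{stab}(b). Hence (G5) and Lemma~\ref{stab}(c) give $|\mathcal E|\le n_*$. For an integer $r$, consider $n_*+1$ sites spaced by $2r$ along a coordinate direction from $x_*$. One of them, to be called $y(r)$, is at distance at least $r$ from all centers of $\mathcal E$. At $y=y(n_*^4)$, the Feynman--Hellmann formula, (G1) and \eqref{const} yield
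\[F_y'(0)=\kappa\sum_if'(E_i)\,p_i+O(e^{-cn_*^4}).\]
Since $\sum_ip_i=1$ and $f'\ge c$, flatness forces $|\kappa|\le e^{-cn_*^4}$. In particular $j\in\mathcal E$.

\emph{The edge modes.} Now take $y=y(n_*^2)$, so that $|y-x_*|\le2n_*^3$. Put $c_l=k_lf'(E_l)p_l$, and let $l_0$ maximize $|c_l|$ over $\mathcal E$. By (G1),
\begin{equation}\label{clow}
|c_{l_0}|\ge|c_j|\ge e^{-C\lambda n_*^3}.
\end{equation}
The modes outside $\mathcal E$ contribute $O(e^{-cn_*^4})$ to $F_y$. Those in $\mathcal E$ are remote, with $t_l\le e^{-cn_*^2}$. Flatness, \eqref{pole} and \eqref{clow} therefore imply
\[\Big|\sum_{l\in\mathcal E}\frac{c_l\,v}{1-vG_l}\Big|\le|c_{l_0}|\,e^{-cn_*^2},\qquad|v|\le\eta .\]
By Cauchy's estimate, $|\sum_{\mathcal E}c_lG_l^m|\le\eta^{-n_*}|c_{l_0}|e^{-cn_*^2}$ for $0\le m<n_*$. We combine these inequalities with the coefficients of the polynomial
\[\prod_{l\in\mathcal E\setminus\{l_0\}}\frac{X-G_l}{G_{l_0}-G_l},\]
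which by Lemma~\ref{remote} are at most $L^{Cn_*}$. The result is $|c_{l_0}|\le|c_{l_0}|\exp(C\lambda n_*-cn_*^2)$, which is impossible for large $L$.
\end{proof}

\subsection{Normal forms along the trajectory}

The iteration used here is Arnold's \cite{Ar}. The modes are brought in gradually, as in \cite{FSW}, and the Fourier indices are weighted by position, as in \cite{Bo}. It is arranged so as to follow the given initial point, and to be holomorphic in the potential.

We may assume that $a\le\gamma$, and we put $s=a/4$ and $\nu=\frac1{10}(1+d/\zeta)^{-1}$. The scales are
\[\ell_n=(1.1)^n\ell_0,\qquad L_n=\ell_n^{1/\zeta},\qquad\Lambda^n=\Lambda_{2L_n}(0),\]
where $\ell_0$ is determined by $A=e^{a\ell_1}$, and is thus large. After dividing the solution by $A$ we have
\begin{equation}\label{small}
|\beta|\le1,\qquad|U_0(x)|\le e^{-a\ell_1-a|x|^\zeta}.
\end{equation}
Theorem~\ref{flat} will be used with $\theta=\nu\zeta$, and with $\mu+1$ in place of $\mu$. Let $\G=\bigcap_{n\ge1}\G_{L_n}$.

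\medskip\noindent\emph{Labels.} Let $\eta_n$ be the largest power of $2$ not exceeding the $\eta$ of scale $L_n$. Partition the configurations according to the dyadic cube of side $\eta_n$ which contains $(V_x)_{x\in\Lambda^n}$. These \emph{cells} of the generations $n=1,2,\dots$ are nested. In each cell which meets $\G$ we fix a reference point in $\G$. By Lemma~\ref{stab}, the modes $(E^n_j,\psi^n_j)$ of $\Lambda^n$ are holomorphic on the complex $\eta_n$-neighborhood $\UU_n$ of the cell.

Let $J_0=\emptyset$, and let $J_n$ be the set of modes of $\Lambda^n$ which at the reference point are centered in $\Lambda_{L_n}(0)$. Along a nested sequence of cells we identify modes with their partners. Then $J_n\subset J_{n+1}$, and on $\UU_{n+1}\subset\UU_n$
\begin{equation}\label{match}
|E_j^{n+1}-E_j^n|+\|\psi_j^{n+1}-\psi_j^n\|\le L_n^Ce^{-\gamma L_n},\qquad j\in J_n .
\end{equation}
To $j\in J_i\setminus J_{i-1}$ we assign the weight $[j]=\ell_i$, and the center $x_j$ which it has in generation $i$. Then $|x_j|^\zeta\le[j]$. If $i\ge2$, Lemma~\ref{stab}(b), applied in the reverse direction, also gives $|x_j|\ge L_{i-1}-C\log L_i$. By \eqref{match} the later centers stay within $C\log L_i$ of $x_j$, so that on $\UU_n$
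\begin{equation}\label{psin}
|\psi^n_j(x)|\le L_n^Ce^{-\gamma|x-x_j|}.
\end{equation}
Vectors indexed by $J_n$ are extended by zero when needed, and $\|\cdot\|$ denotes their maximum norm.

For $k\in\Z^{J_n}$ let $|k|=\sum_j[j]\,|k_j|$. At most $C\ell^{d/\zeta}$ modes have weight $[j]\le\ell$. Hence, for $t>0$,
\begin{equation}\label{entropy}
\sum_ke^{-t|k|}=\prod_j\coth(t[j]/2)\le\exp(Ct^{-d/\zeta}).
\end{equation}
Optimizing in $t$, one finds at most $\exp(CK^{1-10\nu})$ vectors with $|k|\le K$.

\medskip\noindent\emph{Truncated Hamiltonians.} For $(z,w)\in\mathbb C^{J_n}\times\mathbb C^{J_n}$ let $I_j=z_jw_j$, and define a lattice state $U^n(z,w)$ as follows. For \eqref{NLS}, $f(E)=E$, and $u$ and $\bar u$ are replaced by $\sum z_j\psi_j^n$ and $\sum w_j\psi_j^n$. For \eqref{KG}, $f(E)=\sqrt E$ and
\[q=\sum_j\frac{z_j+w_j}{\sqrt{2f(E^n_j)}}\,\psi^n_j,\qquad\dot q=-i\sum_j\sqrt{f(E_j^n)/2}\;(z_j-w_j)\,\psi^n_j .\]
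With $\mathcal W=\frac\beta2u^2\bar u^2$, respectively $\frac\beta4q^4$, put
\[\HH_n=\sum_{j\in J_n}f(E_j^n)I_j+\sum_x\mathcal W\big(U^n(x)\big).\]
For real potentials and $w=\bar z$, Hamilton's equations $i\dot z=\partial_w\HH_n$, $i\dot w=-\partial_z\HH_n$ are the equations of motion in $\Lambda^n$, with the cubic term projected on the modes $J_n$.

On the polydisc $\mathcal P_n=\{|z_j|,|w_j|<e^{-s[j]}\}$, the bound \eqref{psin} and the inequality $\big||x|^\zeta-|x_j|^\zeta\big|\le|x-x_j|$ give
\begin{equation}\label{Un}
|U^n(x)|\le L_n^Ce^{-s|x|^\zeta}.
\end{equation}
The difference $U^{n+1}(x)-U^n(x)$ consists of the errors \eqref{match} and of the terms with $j\in J_{n+1}\setminus J_n$. The latter are bounded by $L_n^Ce^{-s\ell_{n+1}-\gamma|x-x_j|}$. Multiplying by three factors \eqref{Un} and using $4s\le\gamma$, we get on $\mathcal P_{n+1}$
\begin{equation}\label{dH}
\Big|\HH_{n+1}-\HH_n-\sum_{j\in J_{n+1}\setminus J_n}f(E_j^{n+1})I_j\Big|\le L_n^Ce^{-4s\ell_n}.
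\end{equation}
This holds also for $n=0$, with $\HH_0=0$, since all coordinates in $\mathcal P_1$ are below $e^{-s\ell_1}$.

Let $a_n$ be the point for which $U^n(a_n)=\sum_{j\in J_n}\psi_j^n\sum_x\psi_j^n(x)U_0(x)$. By \eqref{small}--\eqref{psin}, the coordinates of $a_{n+1}$ with $j\in J_n$ differ from those of $a_n$ by at most $L_n^Ce^{-4s\ell_n}$. The remaining ones are at most $e^{-3s\ell_{n+1}}$.

\medskip\noindent\emph{The iteration.} Let $s_0=s$ and $s_{n+1}=s_n+\sigma_n$, with $\sigma_n=\frac s{200}(n+1)^{-2}$. Thus $s_n\le1.01s$. Further, let
\[\varepsilon_n=e^{-3.5s\ell_n},\quad b_n=e^{-1.2s\ell_n},\quad K_n=\ell_n^{1+\nu},\quad\delta_n=\exp(-\ell_n^{1-3\nu}),\quad\varrho_n=\delta_n^5 .\]
The domains
\[D(\sigma,\varrho,\xi)=\big\{(z,w):\ |z_j|,|w_j|<e^{-\sigma[j]},\ |I_j-I_j(\xi)|<\varrho\ \mbox{ for all }j\big\}\]
are invariant under the rotations $\Rot_\vartheta:(z_j,w_j)\mapsto(e^{i\vartheta_j}z_j,e^{-i\vartheta_j}w_j)$. Their images under $I$ are convex.

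At stage $n$, for a potential $W\in\UU_n$, we shall have a point $\xi_n$ whose coordinates are bounded by $e^{-2s[j]}$, and a holomorphic symplectic map $\Phi_n$ from $D_n=D(s_n,\varrho_n,\xi_n)$ into $\mathcal P_n$, such that
\begin{gather}
\Phi_n(\xi_n)=a_n,\qquad\|D\Phi_n-1\|\le\sum_{i<n}e^{-s\ell_i},\label{ind1}\\
\HH_n\circ\Phi_n=f(E^n)\cdot I+h_n(I)+P_n,\qquad|P_n|\le\varepsilon_n,\label{ind2}\\
\|\nabla h_n(I)-\nabla h_n(I')\|\le\|I-I'\|^{1/4}\sum_{i<n}e^{-s\ell_i/3}.\label{ind3}
\end{gather}
Here $h_n$ is holomorphic on $I(D_n)$, and both sums are below $1/2$. The nonlinear frequency shift is $\omega_n=\nabla h_n(I(\xi_n))$. Stage $0$ is empty. The passage to stage $n\ge1$ requires
\begin{equation}\tag{N$_n$}
\big|k\cdot\big(f(E^n)+\omega_{n-1}\big)\big|>\delta_n\qquad\mbox{for all $k\in\Z^{J_n}$ with $0<|k|\le K_n$.}
\end{equation}

\begin{lemma}[One step]\label{step}
Suppose that stage $n$ has been reached for $W\in\UU_{n+1}$, and that {\rm(N$_{n+1}$)} holds. Then stage $n+1$ can be reached, with $\|\omega_{n+1}-\omega_n\|\le e^{-s\ell_n/2}$ and, for all real $\vartheta$,
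\begin{equation}\label{conv}
\|\Phi_{n+1}(\Rot_\vartheta\xi_{n+1})-\Phi_n(\Rot_\vartheta\xi_n)\|\le e^{-2s\ell_n}.
\end{equation}
The set $\mathcal O_n\subset\UU_n$ on which {\rm(N$_1$)}, \dots, {\rm(N$_n$)} hold is open. On it, $\omega_n$ is a holomorphic function of $(W_x)_{x\in\Lambda^n}$ which is determined by the cell of generation $n$. For real $W$, the shift $\omega_n$ is real, and the subspace $w=\bar z$ contains $\xi_n$ and is preserved by $\Phi_n$.
\end{lemma}

\begin{proof}
We write $\lesssim$ for inequalities which hold up to a factor $e^{o(\ell_n)}$. Such a factor absorbs $L_n^C$, $\delta_{n+1}^{-1}$ and $\exp(C\sigma_n^{-d/\zeta})$, since $n\le C\log\ell_n$.

Extend $\Phi_n$ by the identity in the new coordinates. By \eqref{ind1} and the contraction principle, $\Phi_n(\xi)=a_{n+1}$ has a locally unique solution $\xi$ with $\|\xi-\xi_n\|\le e^{-3s\ell_n}$. Put
\[D^{(t)}=D\big(s_n+t\sigma_n/4,\ (5-t)\varrho_{n+1},\ \xi\big),\qquad t=0,1,2,3 .\]
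The set $D^{(0)}$ lies in the domain of the extended map. The $b_n$-neighborhood of $D^{(t+1)}$ lies in $D^{(t)}$, because $b_n$ is much smaller than both $\varrho_{n+1}$ and $\sigma_ne^{-1.01s\ell_{n+1}}$. By \eqref{match}, \eqref{dH} and \eqref{ind2}, on $D^{(0)}$
\[\HH_{n+1}\circ\Phi_n=N(I)+P,\qquad N=f(E^{n+1})\cdot I+h_n,\qquad|P|\le2\varepsilon_n .\]
By (N$_{n+1}$) and \eqref{ind3}, $|k\cdot\nabla N|\ge\delta_{n+1}/2$ there, for $0<|k|\le K_{n+1}$.

Expand $P\circ\Rot_\vartheta=\sum_ke^{ik\cdot\vartheta}P^k$. A shift of each $\vartheta_j$ by $\pm i\sigma_n[j]/4$ shows that $|P^k|\le2\varepsilon_ne^{-\sigma_n|k|/4}$ on $D^{(1)}$. Let $P^<$ and $P^>$ be the sums of $P^k$ over $0<|k|\le K_{n+1}$ and over $|k|>K_{n+1}$, and let
\[\chi=i\sum_{0<|k|\le K_{n+1}}\frac{P^k}{k\cdot\nabla N}.\]
By \eqref{entropy}, $|P^<|+|\chi|\lesssim\varepsilon_n$ and $|P^>|\le\varepsilon_n^2$ on $D^{(1)}$. With the bracket $\{F,G\}=-i\sum_j(\partial_{z_j}F\,\partial_{w_j}G-\partial_{w_j}F\,\partial_{z_j}G)$ one has $\{\chi,N\}=P^<$.

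By Cauchy's estimate, the Hamiltonian flow $\phi^t$ of $\chi$ maps $D^{(3)}$ into $D^{(2)}$ for $|t|\le1$, and
\begin{equation}\label{flow}
\|\phi^t-{\rm id}\|\lesssim\varepsilon_n/b_n=e^{-2.3s\ell_n}.
\end{equation}
We set $\Phi_{n+1}=\Phi_n\circ\phi^1$ and $\xi_{n+1}=\phi^{-1}(\xi)$. The $b_n$-neighborhood of $D_{n+1}$ lies in $D^{(3)}$. Thus $\|D\phi^1-1\|\lesssim e^{-1.1s\ell_n}$ on $D_{n+1}$, which gives \eqref{ind1}. The bound \eqref{conv} follows from \eqref{flow} and \eqref{ind1}. A coordinate of weight $\ell_i$ enters with size at most $e^{-3s\ell_i}$, and moves by $\lesssim e^{-2.3s\ell_l}$ in each step $l\ge i-1$. It therefore stays below $e^{-2s\ell_i}$, as required of $\xi_{n+1}$.

Taylor's formula gives $\HH_{n+1}\circ\Phi_{n+1}=N+P^0+P_{n+1}$, with
\[P_{n+1}=P^>+\int_0^1\{P-(1-t)P^<,\chi\}\circ\phi^t\,dt .\]
Hence $|P_{n+1}|\lesssim\varepsilon_n^2/b_n^2=e^{-4.6s\ell_n}$, which is below $\varepsilon_{n+1}=e^{-3.85s\ell_n}$.

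The average $P^0$ is holomorphic and rotation invariant. It is thus constant on the fibres of $I$, which are products of annuli or of pairs of intersecting discs. The local sections $z_j={\rm const}\neq0$ show that it is a holomorphic function of $I$. We put $h_{n+1}=h_n+P^0$. The $b_n^2$-neighborhood of $I(D_{n+1})$ lies in $I(D^{(0)})$. On $I(D_{n+1})$, therefore, $\nabla P^0$ is bounded by $2e^{-1.1s\ell_n}$, and its Lipschitz constant is at most $Ce^{1.3s\ell_n}$. By interpolation, its H\"older constant of order $1/4$ is at most $Ce^{-s\ell_n/2}$. This proves \eqref{ind3} and, with \eqref{flow}, the bound on $\omega_{n+1}-\omega_n$.

Once the cell is given, the construction involves no choices. Each of its operations preserves holomorphic dependence on $W$, and (N$_n$) consists of finitely many strict inequalities. For real $W$ one has $\overline{P^k}=P^{-k}$ on $w=\bar z$, so that $\chi$ and $P^0$ are real there. The remaining assertions follow by induction.
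\end{proof}

\subsection{Spectral averaging for the nonlinear frequencies}

Call $V\in\G$ \emph{$n$-nonresonant} if it satisfies (N$_i$), with $2\delta_i$ in place of $\delta_i$, for all $i\le n$. For such $V$,
\begin{equation}\label{ball}
\{W:\|W-V\|_\infty<\varrho_i\}\subset\mathcal O_i,\qquad1\le i\le n .
\end{equation}
Indeed, if this is known below $i$, Cauchy's estimate shows that the increments $\omega_{l+1}-\omega_l$, $l\le i-2$, have Lipschitz constants at most $2e^{-s\ell_l/2}/\varrho_{l+1}$ on the $i$-th ball. These add up to less than one. The expression in (N$_i$) thus varies on that ball by at most $K_iL_i^C\varrho_i<\delta_i$.

We now trade one value of the potential for the small denominator as a variable of integration. Theorem~\ref{flat} controls both the degeneracy and the multiplicity of this substitution, through the following familiar fact (cf.\ \cite{Ru}). If a smooth real function satisfies $|\Psi^{(m)}|\ge m!\,b$ on an interval, then in that interval
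\begin{equation}\label{sub}
|\{|\Psi|\le\delta\}|\le6\,(\delta/b)^{1/m}.
\end{equation}
To see this, note that a closed set of measure $M>0$ contains $m+1$ points spaced by at least $M/m$. The $m$-th divided difference of $\Psi$ at such points of the sublevel set has modulus at least $b$, and at most $\delta(2m/M)^m/m!$.

\begin{lemma}\label{meas}
For $n\ge1$, the set $\mathcal B_n$ of those $V\in\G$ which are $(n-1)$-nonresonant but not $n$-nonresonant satisfies
\[\PP(\mathcal B_n)\le\exp\big(-\tfrac12\ell_n^{1-4\nu}\big).\]
\end{lemma}

\begin{proof}
We use the frequency shift of an earlier stage, whose domain of holomorphy is larger. Let $n'$ be the largest index $i\ge1$ with $\ell_i\le\ell_n^{1-2\nu}$, or $n'=0$ if there is none. Then $n'<n$ and $\ell_{n'}\ge\ell_n^{1-2\nu}/1.1$, so that $\|\omega_{n-1}-\omega_{n'}\|\le\delta_n/K_n$. Hence for each $V\in\mathcal B_n$ there is $k$, with $0<|k|\le K_n$, such that
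\[|\Psi_k(V)|\le3\delta_n,\qquad\Psi_k:=k\cdot\big(f(E^n)+\omega_{n'}\big).\]
Let $\tau$ be the largest power of $2$ below $\exp(-\ell_n^{1-4.5\nu})$. It satisfies $4\tau\le\eta_n$, and $2\tau\le\varrho_i$ for $1\le i\le n'$. We claim that there are $y\in\Lambda^n$ and $1\le m\le\ell_n^\nu$ such that
\begin{equation}\label{claim}
|\partial^m\Psi_k/\partial V_y^m|\ge\tfrac12\,m!\,\exp(-\ell_n^\nu)
\end{equation}
at all configurations obtained from $V$ by changing $V_y$ by at most $\tau$.

Choose $j\in J_i\setminus J_{i-1}$ with $|k_j|=\|k\|\ge1$, and let $i'=\min\{i+1,n\}$. We decompose
\begin{equation}\label{tele}
\Psi_k=k\cdot f(E^{i'})+\sum_{l=i'}^{n-1}k\cdot\big(f(E^{l+1})-f(E^l)\big)+\sum_{l=0}^{n'-1}k\cdot(\omega_{l+1}-\omega_l).
\end{equation}
Theorem~\ref{flat}, at scale $L_{i'}$, provides $y$ with $|y-x_j|\le2\ell_{i'}^\nu$ and $m\le\ell_{i'}^\nu$ for which the $m$-th derivative of the first term is at least $m!\,\|k\|\exp(-\ell_{i'}^\nu)$ in modulus. Over the segment in question this derivative varies by at most $m!\,\|k\|L_{i'}^{Cm}\tau$, which is negligible in comparison.

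In the first sum $l\ge i+1$, so the modes of $J_{l+1}\setminus J_l$ are centered at distance at least $L_l/20$ from $y$. By the Feynman--Hellmann formula, \eqref{match} and \eqref{psin}, the first $V_y$-derivative of the $l$-th term is at most $\|k\|e^{-cL_l}$ on a complex disc of radius $\eta_{l+1}/2$.

In the second sum, the $l$-th term does not depend on $V_y$ unless $y\in\Lambda^{l+1}$. This forces $\ell_l\ge c\ell_{i'}$, since either $i=1$ or $|y|\ge L_{i-1}/2$. By \eqref{ball} and Lemma~\ref{step}, the term is at most $\|k\|L_l^Ce^{-s\ell_l/2}$ on a disc of radius $\varrho_{l+1}$.

In both cases $m\le C\ell_l^\nu$, so Cauchy's estimate costs at most a factor $m!\exp(C\ell_l^{1-2\nu})$. The two sums together thus contribute at most $m!\,\|k\|e^{-c\ell_{i'}}$ to the $m$-th derivative of \eqref{tele}. This proves \eqref{claim}.

Now fix $y$ and all the $V_x$ with $x\ne y$, and divide the range of $V_y$ into dyadic intervals of length $\tau$. Each of the resulting segments lies in a single cell of generation $n$. On it the labels and the functions $\Psi_k$ are therefore fixed, and by \eqref{entropy} there are at most $\exp(\ell_n^{1-9\nu})$ vectors $k$ to consider. If the segment contains a point of $\mathcal B_n$ to which $(k,y)$ has been associated, then \eqref{claim} holds on all of it. By \eqref{sub}, the part of it on which $|\Psi_k|\le3\delta_n$ then has length at most $C\exp(-\ell_n^{1-4\nu})$. Summing over $k$, the segments and $y$, we obtain
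\[\PP(\mathcal B_n)\le C\,|\Lambda^n|\,\tau^{-1}\exp\big(\ell_n^{1-9\nu}-\ell_n^{1-4\nu}\big),\]
which implies the assertion.
\end{proof}

\subsection{Proof of main result}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{flat} and Lemma~\ref{meas}, the configuration lies in $\G$ and is $n$-nonresonant for all $n$, except on an event of probability at most $C\ell_0^{-\mu-1}\le(\log A)^{-\mu}$. Fix such a configuration. On the compact torus of angles indexed by $\bigcup_nJ_n$ define
\[\Theta_n(\vartheta)=U^n\big(\Phi_n(\Rot_\vartheta\xi_n)\big),\qquad\Theta_0=0 .\]
By \eqref{match} and \eqref{conv}, $\|\Theta_{n+1}-\Theta_n\|_{\ell^2}\le e^{-s\ell_n}$. Hence the $\Theta_n$ converge uniformly to a continuous $\ell^2$-valued function $\Theta$. The $n$-th difference vanishes at $x$ unless $x\in\Lambda^{n+1}$, in which case $|x|^\zeta\le2.2\,\ell_n$. It follows that
\begin{equation}\label{Theta}
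|\Theta(\vartheta)(x)|\le e^{-s|x|^\zeta/3}.
\end{equation}
The frequencies $\Omega^n=f(E^n)+\omega_n$ are real, and converge componentwise to some $\Omega$. Thus $\Theta_n(-t\Omega^n)\to\Theta(-t\Omega)$ in $\ell^2$ for each $t$, boundedly. The limit is almost periodic, being a continuous function evaluated along a one-parameter subgroup of a compact group.

It remains to see that the limit is the solution. The curve $t\mapsto\Rot_{-t\Omega^n}\xi_n$ solves Hamilton's equations for \eqref{ind2} up to the vector field of $P_n$, which on this curve is at most $\varepsilon_n/b_n$. Its image under $\Phi_n$ thus solves those of $\HH_n$ up to $2\varepsilon_n/b_n$. By \eqref{psin} and \eqref{Un}, replacing $H_{\Lambda^n}$ by $H$ and removing the projection on $J_n$ adds an error of at most $L_n^Ce^{-s\ell_n}$, since the discarded modes are centered outside $\Lambda_{L_n}(0)$. For the same reason $\Theta_n(0)=U^n(a_n)\to U_0$.

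We may therefore pass to the limit in the integrated equation of motion. Its right side is locally Lipschitz in $\ell^2$, so that $\Theta(-t\Omega)$ is the unique solution with initial value $U_0$. Undoing the scaling \eqref{small} turns \eqref{Theta} into \eqref{decay}.
\end{proof}

\appendix
\bigskip\noindent{\Large\bf Appendix}

\section{Typical configurations}\label{app:typ}

The proof of Lemma~\ref{typ} uses three known facts. In the first two, $S\subset\Z^d$ is any finite set.
\begin{enumerate}
\item {\bf Spectral averaging} \cite{We,AWbook}. If $h(E)\ge0$ is measurable and depends on the potential only off $x$, then the modes of $S$ satisfy
\begin{equation}\label{sa}
\E\sum_i\psi_i(x)^2h(E_i)\le\|\rho\|_\infty\int\E\,h(E)\,dE .
\end{equation}
This includes the Wegner bound $\E\Tr P_J(H_S)\le\|\rho\|_\infty|S||J|$.
\item The {\bf Minami bounds} \cite{Mi,GV,BHS}. For intervals $J$,
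\[\PP\{\Tr P_J(H_S)\ge n\}\le(\pi\|\rho\|_\infty|S||J|)^n/n!\,.\]
In particular, the probability that two eigenvalues lie within $\alpha$ of each other is at most $C|S|^2\alpha$.
\item {\bf Lifshitz tails} \cite{Si}. For small $\epsilon$, the density of states measure gives mass at most $\exp(-\epsilon^{-1/3})$ to the $\epsilon$-neighborhood of the endpoints of $\Sigma$.
\end{enumerate}

We also need two algebraic remarks. They quantify the device of sending values of the potential to infinity, which is used in \cite[App.~B]{AW}. First, let $m\in\{1,2\}$, and let $\mathcal Q$ be a polynomial in $n$ of the $V_x$, of degree at most $m$ in each. If the coefficient of $\prod V_x^m$ is $b\ne0$, then
\begin{equation}\label{poly}
\E\,|\mathcal Q|^{-1/4}\le C^n|b|^{-1/4}.
\end{equation}
This follows by factoring $\mathcal Q$ in one variable, integrating over that variable, and repeating the argument with the leading coefficient.

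Second, for $S\subset B$ the restriction of $(H_B-E)^{-1}$ to $S$ is the inverse of the Schur complement
\[M_S(E)=H_S-E-\Gamma_S(E).\]
The matrix $\Gamma_S(E)$ does not depend on the potential in $S$, and is supported on the sites of $S$ adjacent to $B\setminus S$. For fixed $E$, the Wegner bound for $B\setminus S$ shows that $\|M_S(E)\|\le L^C$ outside a negligible event. Here \emph{negligible} means of probability at most $L^{-\mu'}$, where $\mu'$ can be made as large as desired by increasing the constants $C$. Unions over polynomially many boxes, sites and eigenvalues are thus permitted.

\begin{proof}[Proof of Lemma~\ref{typ}]
(G1). The upper bound follows from \eqref{loc}, Markov's inequality, and $\psi(x_\psi)^2\ge|B|^{-1}$.

For the lower bound fix $x\ne y$ in $B$. An eigenfunction with $E\notin\sigma(H_{B\setminus\{x\}})$ satisfies $\psi(y)=\varphi(E)\psi(x)$, where
\[\varphi(E)=\sum_{x'\sim x}(H_{B\setminus\{x\}}-E)^{-1}(y,x').\]
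This function does not depend on $V_x$. By \eqref{sa} and $\psi(x_\psi)^2\ge|B|^{-1}$, it suffices to show that for fixed $E\in\Sigma$ the event $|\varphi(E)|<L^{-C|x-y|}$ is negligible.

Let $\pi$ be a shortest lattice path in $B$ from $x$ to $y$, and let $S$ consist of $\pi$ and its neighbors in $B$. Almost surely $\varphi(E)=(H_B-E)^{-1}(y,x)/(H_B-E)^{-1}(x,x)$, which is a ratio of two cofactors of $M_S(E)$. Outside a negligible event, the denominator is at most $L^{C|S|}$, and $|S|\le C|x-y|$. The numerator is affine in each $V_{x'}$ with $x'\in S\setminus\pi$. The coefficient of the product of these variables is, up to sign, the corner cofactor of the tridiagonal matrix $H_\pi-E$, and hence is $\pm1$. Now \eqref{poly} and Markov's inequality give the claim.

(G2). Both statements follow from the Minami bounds. For the second, apply them with $n=\lfloor\lambda^2/2\rfloor$ to a partition into intervals of length $|B|^{-1}$.

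(G3). Condition on the potential outside $Q$, which fixes $E'$ and $E''$. The first statement then follows from the Wegner bound. For the second we may assume $E'\neq E''$. Let $S$ consist of $y$ and its $2d$ neighbors, and form the Schur complement within $Q$. By Cramer's rule,
\[\mathcal Q=\det M_S(E')\,\det M_S(E'')\,\big(g_Q(E')-g_Q(E'')\big)\]
is a polynomial of degree at most two in the potential at each neighbor of $y$. Since $\Gamma_S(y,y)=0$, its top coefficient is $\pm(E'-E'')$. Outside a negligible event the determinants are at most $L^C$ and, by \eqref{poly}, $|\mathcal Q|\ge L^{-C}|E'-E''|$.

(G4). It suffices to treat a grid of intervals $J\subset\Sigma_0$ of length $\alpha_1/2$. Let $Q=\Lambda_{2\lambda_*}(x)$. We show that, with probability at least $|J|L^{-o(1)}$, the box $Q$ makes a site near $x$ a probe for $J$.

We begin with a quantitative form of Wegner's lower bound on the density of states \cite{We,HM}. Write a point of $J$ as $v_0+E_0$, with $v_0\in[v_-+\epsilon,v_+-\epsilon]$ and $E_0\in[0,4d]$. On $S=\Lambda_r(x)$ consider the potentials
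\[V_{x'}=v_0+t+w_{x'},\qquad|t|\le\epsilon/2,\quad|w_{x'}|\le\epsilon/8,\quad w_x=0 .\]
Let $N_t(E)$ count the eigenvalues of $H_Q$ below $E$. By the Feynman--Hellmann formula,
\[\int_{-\epsilon/2}^{\epsilon/2}\Tr\big[1_SP_J(H_Q)\big]\,dt=\int_J\big[N_{-\epsilon/2}(E)-N_{\epsilon/2}(E)\big]\,dE .\]
Decoupling $S$ from its complement is a perturbation of rank at most $Cr^{d-1}$. For $r\ge C/\epsilon$, at least $c(\epsilon r)^d$ of the explicitly known eigenvalues of $(-\Delta)_S$ lie within $\epsilon/4$ of $E_0$. Hence, with $r$ a large multiple of $\epsilon^{-d}$, the last integrand is at least one. For this choice $|S|\le C\lambda^{1/2}$. Integration over $w$ gives
\[\E\Tr\big[1_SP_J(H_Q)\big]\ge(c\epsilon)^{|S|}|J|=|J|L^{-o(1)}.\]
Thus some non-random $y\in S$ has $\E\,P_J(H_Q)(y,y)\ge|J|L^{-o(1)}$. By the Wegner bound, the modes with $\psi(y)^2<R^{-1/8}$ contribute at most $C|Q||J|R^{-1/8}$ to this expectation. Since $P_J(H_Q)(y,y)\le1$, a mode with $E\in J$ and $\psi(y)^2\ge R^{-1/8}$ exists with probability at least $|J|L^{-o(1)}$.

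We must still discard the event $\mathcal A$ that two eigenvalues of $H_Q$ lie within $\alpha_3$. For this we average over a common shift of the potential, as is done in \cite{DE}. Condition on the differences $V_{x'}-V_x$, $x'\in Q$, which determine whether $\mathcal A$ occurs. The shift then ranges over an interval of length
\[Y=(v_+-\max\nolimits_QV)+(\min\nolimits_QV-v_-).\]
By {\bf D}, the logarithm of its conditional density has Lipschitz constant at most $C|Q|$, so that this density is at most $C|Q|/Y$. Furthermore $\PP\{Y\le t\}\le C|Q|^2t^2$, whence $\E\,Y^{-3/2}\le C|Q|^2$. All eigenvalues move rigidly with the shift. By H\"older's inequality, therefore,
\[\PP\big(\mathcal A\cap\{\sigma(H_Q)\cap J\ne\emptyset\}\big)\le C|Q|^2|J|\;\E\big[1_{\mathcal A}Y^{-1}\big]\le C|Q|^4|J|\,\alpha_3^{1/3}.\]
As $\alpha_3\le R^{-1/4}$ and $|Q|\le\lambda^C$, this is much smaller than the preceding lower bound.

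Finally, a cube of radius $R/10$ contains at least $R^d\lambda^{-C}$ disjoint boxes $Q$, and these are independent. The probability that all of them fail is at most $\exp(-R^{1/4}L^{-o(1)})$.

(G5). Place translates of $Q=\Lambda_{\lambda^2}(x)$ periodically, separated by corridors of width one. The min-max principle shows that the expected number of eigenvalues of $H_Q$ within $2\epsilon$ of the endpoints of $\Sigma$ is at most $2^d|Q|$ times the corresponding mass of the density of states. A site is thus exceptional with a probability $\pi_0$ which is smaller than any power of $1/\lambda$. Sites at mutual distances above $2\lambda^2$ are exceptional independently. The probability that a cube of radius $n_*^6$ contains more than $\lambda$ such exceptional sites is at most $(Cn_*^{6d}\pi_0)^\lambda$, which is smaller than any power of $1/L$. A maximal family of them gives the cover.
\end{proof}

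\section{Stability of the modes}\label{app:stab}

The comparison of localized eigenfunctions in different boxes is standard for real potentials; see, e.g., \cite{GK}. We include the argument since complex potentials are needed here.

\begin{proof}[Proof of Lemma~\ref{stab}]
(a) Surround the eigenvalue by a circle whose radius is one third of the spacing bound in (G2). On it, by (G1),
\[|(z-H_B)^{-1}(x,y)|\le L^Ce^{-\gamma|x-y|}.\]
A product of two kernels with this decay has the same decay, at the cost of a factor $|B|$. Hence, if $C_1$ is large, the Neumann series in $W-V$ converges and obeys a bound of the same form.

The Riesz projection $\Pi(W)$ is thus holomorphic, symmetric and of rank one, and its kernel has the same decay. Its diagonal entry at $x_\psi$ differs from $\psi(x_\psi)^2\ge|B|^{-1}$ by less than half of that value. The continued eigenfunction is $\pm\Pi(\cdot,x_\psi)/\sqrt{\Pi(x_\psi,x_\psi)}$. The eigenvalue moves by at most $\|W-V\|_\infty$, because $H_B(V)$ is self-adjoint, and its derivative in $W_y$ is $\Pi(y,y)=\psi(y)^2$.

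(b) Let $\varphi$ be the restriction of the continued $\psi$ to $\Lambda_{r-1}(x_\psi)$. Then $\|(H_{B'}-E)\varphi\|\le L^Ce^{-\gamma r}$. At $W=V$ this locates an eigenvalue $E'$ of $H_{B'}$ within that distance of $E$. Let $\Pi'$ be its continued Riesz projection. For all the indicated $W$,
\[\Pi'\varphi-\varphi=\frac1{2\pi i}\oint\frac{(z-H_{B'})^{-1}(H_{B'}-E)\varphi}{z-E}\,dz=O(L^Ce^{-\gamma r}).\]
Hence $\psi$ is this close to a multiple of $\psi'$. By the normalization the multiple is $\pm1$, up to an error of the same form, and by continuity the sign does not depend on $W$. We absorb it in $\psi'$. Applying $\Pi'$ to $(H_{B'}-E)\varphi$ gives the bound on $E-E'$. The statement on the centers follows from (G1), and the injectivity from orthogonality at $W=V$.

(c) By (G1), each of these modes has at least half of its mass in the concentric cube of radius $2r$. The total mass of all modes in that cube does not exceed its volume.
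\end{proof}

\end{document}
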